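\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\bE{{\mathbf E}}
\def\bP{{\mathbf P}}
\def\F{{\mathcal F}}
\def\A{{\mathcal A}}
\def\per{{\rm per}}
\def\la{\langle}
\def\ra{\rangle}
\def\d{{\rm d}}

\allowdisplaybreaks
\numberwithin{equation}{section}

\title[Scaling limits for the Hwa--Kardar equation]
{Non-Gaussian scaling limits for the Hwa--Kardar equation
in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Hwa--Kardar equation is an anisotropic Burgers equation with
non-conservative noise. It was predicted in 1989 that below dimension four
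its large scales are described by a strongly coupled self-similar field.
We study this scaling limit in dimensions two and three, at fixed coupling.
Firstly, we prove that the rescaled solutions, driven by one white noise, are
relatively compact in mean square, and that every limit is a non-degenerate
adapted function of that noise. Secondly, we show that no limit is Gaussian:
averages of its gradient have a right tail bounded by $\exp(-cv^3)$, and its
third moments satisfy an exact identity. Finally, we prove that the limits
form a compact attractor for the scaling group, which carries a self-similar
non-Gaussian law. Uniqueness of the limit is not proved.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the large-scale behavior of the Hwa--Kardar equation
\begin{equation}\label{HK}
\partial_tu=\partial_x^2u+\Delta_yu-u\,\partial_xu+\rho*\xi,\qquad u(0)=0,
\end{equation}
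where $(x,y)\in\R\times\R^{d-1}$ and $d=2,3$. Here $\xi$ is a space-time white
noise and $\rho$ is a smooth probability density. The drift conserves the
integral of $u$, while the noise does not. Set
\[
\alpha:=\frac{7-d}{6},\qquad \gamma:=\frac{d-1}{2}=3-3\alpha,
\]
and rescale by
\begin{equation}\label{scaling}
\begin{aligned}
u_\lambda(t,x,y)&:=\lambda^{1-\alpha}u(\lambda t,\lambda^\alpha x,\lambda^{1/2}y),\\
\xi_\lambda(t,x,y)&:=\lambda^{2-\alpha}\xi(\lambda t,\lambda^\alpha x,\lambda^{1/2}y).
\end{aligned}
\end{equation}
Then $\xi_\lambda$ is again a standard white noise. The field $u_\lambda$ solves
\eqref{HK} with this noise, with a narrower mollifier, and with the factor
$\lambda^{1-2\alpha}$ in front of $\partial_x^2$. As $\lambda\to\infty$ one
arrives formally at the scale invariant equation
\begin{equation}\label{formal}
\partial_tu=\Delta_yu-\tfrac12\partial_x(u^2)+\xi .
\end{equation}
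It has no small parameter and no smoothing in the direction $x$, and it lies
outside the subcritical theory of singular equations \cite{Hai}. Three
questions arise. Does $u_\lambda$ have non-degenerate limits? Are they
Gaussian? Is there a self-similar limit?

Hwa and Kardar \cite{HK89,HK92} introduced \eqref{HK} as a continuum model of
a running sandpile. They obtained \eqref{scaling} from the renormalization
group, as the scaling of a nontrivial fixed point. In dimension two the same
exponents appeared in the theory of flocking \cite{TT,Ton}, although rotation
invariant flocks are now understood to need a further cubic term
\cite{CS,CJL}. The nature of the fixed point is less clear than its exponents.
Vivo, Nicoli and Cuerno \cite{VNC} simulated the planar equation and compared
it with a Gaussian model having the same exponents. Rodr\'iguez-Fern\'andez and
Cuerno \cite{RC} reported Gaussian one-point statistics for the scalar Burgers
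equation with non-conservative noise.

Rigorous work on related equations has mostly concerned conservative noise.
Stationary solutions on the whole space were constructed in
\cite{BCK,DGR,Dun}. In dimension one the scaling limit is the KPZ fixed point
\cite{MQR,QS}, whose construction rests on exact formulas. In higher
dimensions, tightness and non-triviality were proved for the anisotropic KPZ
equation in \cite{CES}, and Gaussian limits were obtained in \cite{CET,CGT}.
These three works use an explicit Gaussian invariant measure and a coupling
constant that tends to zero. The critical stochastic heat flow \cite{CSZ} is a
non-Gaussian limit in dimension two, obtained from a linear equation whose
noise is attenuated logarithmically. For \eqref{HK} neither an invariant
measure nor an exact solution is known in closed form, and we know of no
earlier construction of its scaling limits.

We work on tori whose periods tend to infinity, at any speed, in the rescaled
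variables. Firstly, we prove that every sequence of rescaled solutions has a
subsequence along which
\[
u_{\lambda_n}(t,\psi)\longrightarrow u(t,\psi)\quad\text{in }L^2(\Omega)
\]
for all times $t$ and test functions $\psi$, when all the equations are driven
by the same white noise. The limit has positive variance whenever $t>0$ and
$\psi\ne0$; see Theorem \ref{limit}. So the limit is a function of the noise.
This is in contrast with the KPZ class, where the limit is a black noise
\cite{HP}.

Secondly, we prove that no limit is Gaussian. For every test function
$\phi\ge0$ we have
\[
\E\exp\big(\theta\la\partial_xu(t),\phi\ra\big)\le\exp\big(C_\phi\theta^{3/2}\big),
\qquad\theta\ge0,
\]
which no non-degenerate Gaussian variable satisfies (Theorem \ref{tail}). We
also find an exact relation between the third and second moments of the limit
(Theorem \ref{third}).

Finally, we show that the set of limits is compact, invariant under
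\eqref{scaling} and attracting. Averaging over it gives a non-Gaussian law
that is exactly self-similar (Theorem \ref{attractor}). We do not prove that
this set is a single point. Thus the first two questions are answered, and the
third is answered up to taking a mixture of limits.

The main difficulty is non-degeneracy. The small scales of $u$ act as an eddy
viscosity, and if it exceeded the predicted size by even a logarithm, the limit
could vanish. We therefore need to show that characteristics travel a distance
$O(t^\alpha)$ in time $t$, with no loss (Theorem \ref{disp}). To do so we
discretize time dyadically and average over the noise in each window. By
Galilean invariance the averaged solution satisfies Oleinik's one-sided
inequality \cite{Ole}, although the solution itself does not.

Several ideas are taken from earlier work. Galilean invariance is a standard
tool for the randomly forced Burgers equation \cite{BCK,DGR}. Bounding the
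displacement of paths by height fluctuations goes back to Newman and Piza
\cite{NP}. The dyadic martingale decomposition is of the kind used in
\cite{MW,PUW}, and our compactness criterion is a variant of that of Da Prato,
Malliavin and Nualart \cite{DMN}. A cubic right tail was predicted for
one-dimensional Burgers turbulence in \cite{Pol,GM}.

The paper is organized as follows. Section \ref{sec2} introduces the
regularized equation and its characteristics. Section \ref{sec3} contains the
displacement estimate. In Section \ref{sec4} we construct the scaling limits,
and in Section \ref{sec5} we show that they are not Gaussian. Section
\ref{sec6} treats the attractor. Two standard arguments are deferred to the
Appendix.

\medskip
{\bf Notations.}
We write $z=(x,y)$ and $\mathcal D:=C_c^\infty(\R^d)$. The inner product and
norm of $L^2(\R^d)$ are $\la\cdot,\cdot\ra$ and $\|\cdot\|$, and
$u(t,\psi):=\la u(t),\psi\ra$. The ball of radius $R$ about the origin is
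$\mathcal B_R$, and $P_t:={\rm e}^{t\Delta_y}$ acts in $y$ only. The noise
$\xi$ is an isonormal process over $H:=L^2(\R_+\times\R^d)$. It generates the
probability space $(\Omega,\F,\P)$ and the filtration $(\F_t)$, and
$D=(D_r)_{r\ge0}$ is its Malliavin derivative. Let $B=(B^1,B^\perp)$ be an
independent Brownian motion in $\R\times\R^{d-1}$, with law $\bP$ and
expectation $\bE$. For $1\le p<\infty$ the norm of $L^p(\P\otimes\bP)$ is
$\|\cdot\|_p$, while $\|\psi\|_\infty:=\sup|\psi|$. Constants $c,C$ depend only
on $d$ and on their subscripts.

\section{Well-posedness and characteristics}\label{sec2}

\begin{definition}\rm
A {\em cutoff} is $\kappa=(\nu,\rho,N_1,N_2)$, where $\nu,N_1,N_2>0$ and
$\rho\in\mathcal D$ is an even probability density. Its size is
\[
|\kappa|:=\max\Big\{\nu,\ \max_{z\in{\rm supp}\,\rho}|z|,\ N_1^{-1},\ N_2^{-1}\Big\},
\]
and we assume $|\kappa|\le1$. A sequence of cutoffs is {\em vanishing} if
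$|\kappa_n|\to0$.
\end{definition}

Let $Q:=[-N_1/2,N_1/2)\times[-N_2/2,N_2/2)^{d-1}$. Periodic functions have $Q$
as their cell, and $\psi^\per$ is the sum of the translates of $\psi$ by the
periods. Set $L:=\nu\partial_x^2+\Delta_y$ and
$W(t,z):=\xi\big(1_{[0,t]\times Q}\,\rho^\per(z-\cdot)\big)$. We study
\begin{equation}\label{eq}
\d u=(Lu-u\,\partial_xu)\,\d t+\d W,\qquad u(0)=0 .
\end{equation}
If \eqref{HK} is posed with periods $\lambda^\alpha N$ and $\lambda^{1/2}N$,
then $u_\lambda$ solves \eqref{eq} for a cutoff whose size tends to zero as
$\lambda,N\to\infty$.

The next proposition is proved in Appendix \ref{appA}.

\begin{prop}\label{wp}
Equation \eqref{eq} has a unique periodic solution $u=u_\kappa$ that is smooth
in $z$. It is adapted and centered, its law is invariant under spatial
translations, and $\sup_{t\le T,z}|u|$ has all moments. Moreover $u$ is a $C^1$
function of $W$. Its derivative with respect to an additional periodic force
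$f$ is the solution of
\begin{equation}\label{lin}
\partial_tw=Lw-\partial_x(uw)+f,\qquad w(0)=0 .
\end{equation}
\end{prop}

We call translation invariance in law {\em homogeneity}. If the derivative of
a functional $F$ with respect to the force is $\int\!\int_Qk(r)f(r)\,\d z\,\d r$
with $k$ periodic, then
\begin{equation}\label{mall}
D_rF=1_Q\,\big(\rho*k(r)\big),\qquad \|D_rF\|\le\|k(r)\|_{L^2(Q)} .
\end{equation}
The functionals used below are $C^1$, and they and their derivatives have all
moments. Hence they are Malliavin differentiable \cite[Chapter 5]{Bog}. The
Clark--Ocone formula \cite[Section 1.3]{Nua} states that $\E[F|\F_r]$ is the
stochastic integral of $\E[D_rF|\F_r]$, plus a constant. With the inequalities
of Burkholder, Minkowski and Jensen it gives, for $p=2,4$,
\begin{equation}\label{CO}
\big\|\E[F|\F_{t_2}]-\E[F|\F_{t_1}]\big\|_p^2
\le C\int_{t_1}^{t_2}\Big\|\E\big[\|D_rF\|^2\,\big|\,\F_r\big]\Big\|_{p/2}\d r,
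\end{equation}
where $C=1$ if $p=2$.

\begin{lemma}[Galilean invariance]\label{gal}
Let $c$ be a deterministic function on $[t_0,\infty)$ with $c(t_0)=0$ and
$\dot c$ Lipschitz. Let $v$ solve the equation in \eqref{eq} for $t\ge t_0$,
with the additional force $\ddot c$ and with $v(t_0)=u(t_0)+\dot c(t_0)$.
Conditionally on $\F_{t_0}$, the field $v$ has the same law as
$\dot c(t)+u(t,x-c(t),y)$.
\end{lemma}

\begin{proof}
The field $v(t,x+c(t),y)-\dot c(t)$ starts from $u(t_0)$. It solves the equation
without additional force and with the noise $\int_{t_0}^t\d W(r,x+c(r),y)$.
This noise is independent of $\F_{t_0}$ and has the covariance of $W-W(t_0)$.
\end{proof}

The {\em backward characteristic} from $(t,z)$ is defined in $\R^d$, for
$0\le s\le t$, by
\[
X_s=x-A_s+\sqrt{2\nu}B^1_s,\quad Y_s=y+\sqrt2B_s^\perp,\quad
A_s=\int_0^su(t-s',X_{s'},Y_{s'})\,\d s' .
\]
The {\em forward characteristic} $\hat Z=(\hat X,\hat Y)$ from $(r,z)$ solves
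\[
\d\hat X_t=u(t,\hat Z_t)\,\d t+\sqrt{2\nu}\,\d B^1_t,\qquad
\d\hat Y_t=\sqrt2\,\d B_t^\perp,\qquad \hat Z_r=z .
\]
For fixed $\xi,B,y$, the maps $x\mapsto X_s$ and $x\mapsto\hat X_t$ are increasing
diffeomorphisms of $\R$ that commute with translation by $N_1$. For
$0<\tau\le t$ define the mean displacement and the averaged solution by
\[
b_{t,\tau}(z):=\bE A_\tau,\qquad U_{t,\tau}(z):=\E[u(t,z)|\F_{t-\tau}] .
\]
Then $x\mapsto x-b_{t,\tau}(x,y)$ is increasing. We put $U_{t,\tau}:=0$ for
$\tau>t$.

\begin{lemma}\label{forward}
Let $0\le r<t$ and $\psi\in\mathcal D$, and set
$q(r,z)=q^{t,\psi}(r,z):=\bE\psi(\hat Z_t)$.
\begin{enumerate}
\item[(i)] Under $\P\otimes\bP$, the variables $\hat X_t-x$ and $x-X_{t-r}$
have the same law.
\item[(ii)] $D_ru(t,\psi)=1_Q\,(\rho*q^\per(r))$, and
$q^\per(r,z)=\bE\psi^\per(\hat Z_t)$.
\item[(iii)] $\|\partial_xq(r)\|_{L^1}\le\|\partial_x\psi\|_{L^1}$ and
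$\int q(r)=\int\psi+\la b_{t,t-r},\partial_x\psi\ra$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $B$ and $y$. The inverse of $\Phi:x\mapsto\hat X_t$ is the backward flow
from $(t,\cdot,\hat Y_t)$, driven by the Brownian motion $B_{t-s}-B_t$. By
monotonicity and homogeneity,
\[
\P(\Phi(0)>h)=\P(\Phi^{-1}(h)<0)=\P(\Phi^{-1}(0)<-h),
\]
which gives (i). The function $q$ solves $\partial_rq+Lq+u\,\partial_xq=0$,
the adjoint of \eqref{lin}. So (ii) follows from \eqref{mall}. Composition with
$\Phi$ preserves the total variation in $x$, which gives the inequality in
(iii). Changing variables to $\hat Z_t$, we find
$\int q(r)=\bE\int\psi\,(1-\partial_xA_{t-r})\,\d z$. An integration by parts
completes the proof.
\end{proof}

Next we perturb the solution by a constant. Fix $0<\tau\le t$ and $a\in\R$, and
put $t_0:=t-\tau$. Let $u^a$ equal $u$ before $t_0$, and solve the equation from
$u(t_0)+a$ afterwards. Its backward characteristics, driven by the same $B$,
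are denoted by $X^a$ and $A^a$. Define the periodic function $g^a$ by
\[
\partial_tg^a=Lg^a-\tfrac12\big((u^a)^2-u^2\big),\qquad g^a(t_0)=0 .
\]
Differentiating in $x$ shows that $\partial_xg^a=u^a-u-a$.

\begin{lemma}\label{boost}
We have $a\,b_{t,\tau}\le-g^a(t)$ and
\begin{equation}\label{meang}
\E[g^a(t,z)|\F_{t-\tau}]=-\frac{a^2\tau}2-\int_{x-a\tau}^xU_{t,\tau}(x',y)\,\d x' .
\end{equation}
Consequently, for $h\ge0$,
\begin{equation}\label{ole}
\E[b_{t,\tau}|\F_{t-\tau}]=\tau U_{t,\tau},\qquad
U_{t,\tau}(x+h,y)-U_{t,\tau}(x,y)\le\frac h\tau .
\end{equation}
\end{lemma}

\begin{proof}
The function $g^a$ satisfies
\[
(\partial_t-L+u\,\partial_x)g^a=-au-\tfrac12(u^a-u)^2\le-au .
\]
It\^o's formula along the backward characteristic gives the first claim.

For $0\le s\le\tau$, let $U(s)$ and $V(s)$ be the conditional expectations of
$u(t_0+s)$ and $u(t_0+s)^2$ given $\F_{t_0}$. Then
$\partial_sU=LU-\frac12\partial_xV$. By Lemma \ref{gal}, the function
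$\bar g(s):=\E[g^a(t_0+s)|\F_{t_0}]$ solves
\[
(\partial_s-L)\bar g=-\tfrac12a^2-aU(s,x-as,y)
+\tfrac12\big(V(s,x,y)-V(s,x-as,y)\big).
\]
The function $-\frac12a^2s-\int_{x-as}^xU(s,x',y)\,\d x'$ solves the same
equation, and both vanish at $s=0$. This proves \eqref{meang}.

Now take conditional expectations in the first claim, divide by $a$, and let
$a\to0$ from both sides. We obtain the identity in \eqref{ole}. The inequality
follows because $x-b_{t,\tau}$ is increasing.
\end{proof}

\begin{lemma}\label{interval}
Let $0<s\le t\le|\kappa|^{-1}$. Consider either
\begin{enumerate}
\item[(i)] $F=\int_0^hu(t,x,0)\,\d x$, with $I_s$ the interval between the
positions $X_s$ of the characteristics from $(t,0,0)$ and $(t,h,0)$; or
\item[(ii)] $F=g^a(t,z)$, with $I_s$ the interval between $X_s$ and $X^a_s$.
\end{enumerate}
In both cases
\[
\|D_{t-s}F\|^2\le Cs^{-\gamma}\,\bE\big[|I_s|+N_1^{-1}|I_s|^2\big].
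\]
\end{lemma}

\begin{proof}
The solution of \eqref{lin} is $w=\partial_x\eta$, where
\[
(\partial_t-L+u\,\partial_x)\eta=\int_0^xf\,\d x',\qquad
\eta(t,z)=\bE\int_0^t\!\int_0^{X_s}f(t-s,x',Y_s)\,\d x'\d s .
\]
Define $\eta^a$ in the same way from $u^a$. Differentiating the equation for
$g^a$ shows that its derivative with respect to the force is $\eta^a-\eta$. So
in both cases the derivative of $F$ is
$\int_0^t\bE\int_{I_s}f(t-s,x',Y_s)\,\d x'\d s$, with $I_s$ oriented.

The interval $I_s$ is covered by at most $1+|I_s|/N_1$ periods. Since
$s\le N_2^2$, the density of $Y_s$ on the torus is at most $Cs^{-\gamma}$. Two
applications of the Cauchy--Schwarz inequality give
\[
\Big(\bE\int_{I_s}|f(t-s,x',Y_s)|\,\d x'\Big)^2
\le\bE\Big[|I_s|\Big(1+\frac{|I_s|}{N_1}\Big)\Big]\,
Cs^{-\gamma}\|f(t-s)\|_{L^2(Q)}^2 .
\]
The claim follows from \eqref{mall}.
\end{proof}

\section{The displacement estimate}\label{sec3}

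In this section all times are at most $|\kappa|^{-1}$. In particular
$s^\alpha\le N_1$ for every time $s$ that occurs. We begin with the averaged
solution.

\begin{lemma}\label{Ubound}
For $0<\tau\le t$ we have $\|U_{t,\tau}(z)\|_4\le C\tau^{\alpha-1}$.
\end{lemma}

\begin{proof}
Fix $t$. Write $U_\tau(x):=U_{t,\tau}(x,0)$ and
$\sigma(\tau):=\|U_\tau(0)\|_4$. The function $\sigma$ is bounded and
nonincreasing, and it vanishes for $\tau\ge t$.

Let $\Gamma(v):=v|v|^3$, so that $|v-v'|^4\le8|\Gamma(v)-\Gamma(v')|$. The
variable $\Gamma(U_\tau(h))-\Gamma(U_\tau(0))$ has mean zero. By \eqref{ole},
its positive part is at most $4h\tau^{-1}(|U_\tau(h)|^3+|U_\tau(0)|^3)$. Hence
\begin{equation}\label{incr}
\|U_\tau(h)-U_\tau(0)\|_4^4\le128\,h\,\tau^{-1}\sigma(\tau)^3 .
\end{equation}

Suppose that $\sigma(\tau)>0$. For a small constant $\delta>0$, put
$h:=\delta\tau\sigma(\tau)$ and $\bar U_s:=h^{-1}\int_0^hU_s\,\d x$. In case (i)
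of Lemma \ref{interval} we have $|I_s|\le h+N_1$, by monotonicity and
periodicity. Moreover \eqref{ole} gives
\[
\E\big[\bE|I_s|\,\big|\,\F_{t-s}\big]=h-s\big(U_s(h)-U_s(0)\big).
\]
For $\tau\le s\le2\tau\wedge t$, the $L^2$ norm of this variable is at most
$h+4\tau\sigma(\tau)$. Therefore \eqref{CO} yields
\begin{align*}
\|\bar U_\tau-\bar U_{2\tau}\|_4^2
&\le C\tau^{1-\gamma}h^{-2}\Big(2+\frac h{N_1}\Big)\big(h+4\tau\sigma(\tau)\big)\\
&\le C_\delta\Big(\frac{\tau^{-\gamma}}{\sigma(\tau)}+\frac{\tau^{1-\gamma}}{N_1}\Big).
\end{align*}
By \eqref{incr}, $\|U_\tau(0)-\bar U_\tau\|_4\le(128\delta)^{1/4}\sigma(\tau)$.
Also $\|\bar U_{2\tau}\|_4\le\sigma(2\tau)$. Set
$k(\tau):=\tau^{1-\alpha}\sigma(\tau)$. Using $\gamma=3-3\alpha$ and
$N_1\ge\tau^\alpha$, we obtain
\[
\big(1-(128\delta)^{1/4}\big)k(\tau)
\le2^{\alpha-1}k(2\tau)+C_\delta\big(1+k(\tau)^{-1/2}\big).
\]
Fix $\delta$ with $1-(128\delta)^{1/4}>2^{\alpha-1}$. Then there is
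$\vartheta<1$ such that $k(\tau)\le\vartheta k(2\tau)+C$ whenever $k(\tau)\ge1$.
Since $\sup k$ is finite, $\sup k\le C$.
\end{proof}

The position of a characteristic depends on the field that it samples. The
next lemma bounds the resulting loss.

\begin{lemma}\label{maximal}
Let $\beta$ be a stationary continuous process on $\R$ such that
$x\mapsto x-\beta(x)$ is nondecreasing. Then every real random variable $\Xi$
on the same probability space satisfies
\[
\|\beta(\Xi)\|_4\le C\|\beta(0)\|_4+C\|\Xi\|_4^{2/9}\|\beta(0)\|_4^{7/9}.
\]
\end{lemma}

\begin{proof}
Define $M$ by $M^{7/2}=\sup_{R>0}(2R)^{-1}\int_{-R}^R|\beta|^{7/2}\d x$. The
maximal ergodic inequality in $L^{8/7}$ gives $\|M\|_4\le C\|\beta(0)\|_4$. Let
$m:=|\beta(\Xi)|$. By monotonicity, $|\beta|\ge m/2$ on an interval of length
$m/2$ with one endpoint at $\Xi$. Hence $(m/2)^{9/2}\le(2|\Xi|+m)M^{7/2}$, and
so $m\le CM+C|\Xi|^{2/9}M^{7/9}$. H\"older's inequality finishes the proof.
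\end{proof}

\begin{theorem}\label{disp}
For every cutoff and all $0<s\le t\le|\kappa|^{-1}$, the backward
characteristic from $(t,z)$ satisfies
\begin{equation}\label{Abound}
\|b_{t,s}(z)\|_4\le\|A_s\|_4\le Cs^\alpha .
\end{equation}
The forward characteristic from $(t-s,z)$ satisfies
\begin{equation}\label{Fbound}
\|\hat X_t-x\|_4\le C\big(s^\alpha+\sqrt{\nu s}\,\big).
\end{equation}
\end{theorem}

\begin{proof}
Let $K\ge1$ be the least number such that $\|A_s\|_4\le Ks^\alpha$ for all
$s,t,z$ as above. It is finite, because $|A_s|\le s\sup|u|$. By Jensen's
inequality and Lemma \ref{forward}(i), it suffices to show that $K\le C$.

{\em Step 1: the mean displacement.}
Fix $0<\tau\le t$ and let $a=\pm K^{1/2}\tau^{\alpha-1}$. By Lemma \ref{gal} and
homogeneity, $A^a_s$ has the law of $as+A_s$ for $s\le\tau$. So in case (ii) of
Lemma \ref{interval},
\[
\big\||I_s|\big\|_4=\|A^a_s-A_s\|_4\le3Ks^\alpha .
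\]
Since $\alpha-\gamma=4\alpha-3>-1$, inequality \eqref{CO} gives
\begin{align*}
\big\|g^a(t,z)-\E[g^a(t,z)|\F_{t-\tau}]\big\|_4^2
&\le C\int_0^\tau s^{-\gamma}\Big(Ks^\alpha+\frac{K^2s^{2\alpha}}{N_1}\Big)\d s\\
&\le CK^2\tau^{4\alpha-2}.
\end{align*}
By \eqref{meang} and Lemma \ref{Ubound}, the conditional mean has $L^4$ norm at
most $a^2\tau+C|a|\tau^\alpha$. Thus $\|g^a(t,z)\|_4\le CK\tau^{2\alpha-1}$.
Lemma \ref{boost} gives $|a\,b_{t,\tau}|\le|g^a(t)|+|g^{-a}(t)|$, and therefore
\begin{equation}\label{bK}
\|b_{t,\tau}(z)\|_4\le CK^{1/2}\tau^\alpha .
\end{equation}

{\em Step 2: time discretization.}
Fix $s\le t$ and $z$. Let $\mathcal G_r$ be generated by the whole of $\xi$ and
by $B$ up to time $r$. For a dyadic subinterval $J=[r,r+\tau]$ of $[0,s]$, with
$\tau=2^{-j}s$, the Markov property gives
\[
m_J:=\bE[A_{r+\tau}-A_r\,|\,\mathcal G_r]=b_{t-r,\tau}(X_r,Y_r).
\]
The process $\beta(x'):=b_{t-r,\tau}(x+\sqrt{2\nu}B^1_r+x',Y_r)$ is stationary,
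because $B$ is independent of $\xi$. We apply Lemma \ref{maximal} with
$\Xi=-A_r$ and use \eqref{bK}. The result is
\[
\|m_J\|_4\le CK^{1/2}\tau^\alpha+C(Ks^\alpha)^{2/9}(K^{1/2}\tau^\alpha)^{7/9}
\le CK^{11/18}s^\alpha2^{-7\alpha j/9}.
\]
Let $S_j$ be the sum of $m_J$ over the $2^j$ intervals of level $j$. If $J'$
and $J''$ are the halves of $J$, then $m_{J'}+m_{J''}-m_J$ is
$\mathcal G_{r+\tau}$-measurable and centered given $\mathcal G_r$. So
$S_{j+1}-S_j$ is a sum of $2^j$ martingale differences, and Burkholder's
inequality gives
\[
\|S_{j+1}-S_j\|_4\le CK^{11/18}s^\alpha\,2^{(1/2-7\alpha/9)j}.
\]
In the same way $\|A_s-S_j\|_4\le C2^{-j/2}s\,\big\|\sup|u|\big\|_4\to0$. Since
$7\alpha/9\ge14/27>1/2$, we can sum over $j$. This gives
$\|A_s\|_4\le CK^{11/18}s^\alpha$. Hence $K\le CK^{11/18}$, and $K\le C$.
\end{proof}

\section{Existence of scaling limits}\label{sec4}

We first turn the displacement estimate into estimates for the field.

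\begin{lemma}\label{uniform}
Let $\psi\in\mathcal D$ be supported in $Q$, let
$0\le r<t\le t'\le T\le|\kappa|^{-1}$, and put $q=q^{t,\psi}$. Then, for $R\ge1$,
\begin{gather}
\Big\|\int|q(r)|\,\d z\Big\|_4\le C_{T,\psi},\qquad
\E\int_{|z|>R}|q(r)|\,\d z\le\frac{C_{T,\psi}}R,\label{u1}\\
\E\big\|q^\per(r)-P_{t-r}\psi^\per\big\|_{L^2(Q)}^2
\le C\big((t-r)^{2\alpha}+\nu(t-r)\big)\|\partial_x\psi\|^2,\label{u2}\\
\|u(t,\psi)\|_2\le\sqrt t\,\|\psi\|,\qquad\|u(t,\psi)\|_4\le C_{T,\psi},\label{u3}\\
\|u(t',\psi)-u(t,\psi)\|_2\le C_{T,\psi}(t'-t)^{1/3}.\label{u4}
\end{gather}
\end{lemma}

\begin{proof}
Choose $\phi\in\mathcal D$ with $\phi\ge|\psi|$. Then $|q|\le q^{t,\phi}$, and
the first bound in \eqref{u1} follows from Lemma \ref{forward}(iii) and
\eqref{Abound}.

By homogeneity, the law of the process $\hat Z-z$ does not depend on $z$. Let
$\Sigma=(\Sigma^1,\Sigma^\perp)$ have this law. The second quantity in
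\eqref{u1} is at most $\E\bE\int_{|z|>R}|\psi(z+\Sigma_t)|\,\d z$, which is
bounded by \eqref{Fbound} and Markov's inequality. By Jensen's inequality, the
left side of \eqref{u2} is at most
\[
\E\bE\int_Q\big|\psi^\per(z+\Sigma_t)-\psi^\per(x,y+\Sigma_t^\perp)\big|^2\d z
\le\|\Sigma^1_t\|_2^2\,\|\partial_x\psi\|^2 ,
\]
and \eqref{Fbound} applies again. The same argument gives
\begin{align}
\E\|q^\per(r)\|_{L^2(Q)}^2&\le\|\psi\|^2,\label{q1}\\
\E\big\|(q^{t',\psi}-q^{t,\psi})^\per(r)\big\|_{L^2(Q)}^2
&\le\|\Sigma_{t'}-\Sigma_t\|_2^2\,\|\nabla\psi\|^2.\label{q2}
\end{align}
We also have $\|q^\per(r)\|_{L^2(Q)}^2\le\|\psi\|_\infty\int|q(r)|$. So
\eqref{u3} follows from \eqref{CO}, \eqref{q1} and \eqref{u1}.

For \eqref{u4}, let $-\beta(x')$ be the displacement in $x$ during $[t,t']$ of
the forward characteristic from $(t,x+x',\hat Y_t)$. Lemma \ref{maximal}, with
$\Xi=\hat X_t-x$, and \eqref{Fbound} give
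$\|\Sigma_{t'}-\Sigma_t\|_4\le C_T(t'-t)^{7/18}$. We conclude by \eqref{CO},
using \eqref{q2} for $r<t$ and \eqref{q1} for $t<r<t'$.
\end{proof}

The next lemma says that the solution is asymptotically insensitive to the
small scales of the noise.

\begin{lemma}\label{compact}
Let $(\kappa_n)$ be vanishing, $t>0$ and $\psi\in\mathcal D$. For every
$\delta>0$ there is a compact set $\mathcal C\subset H$ such that
\[
\limsup_{n\to\infty}\E\,{\rm dist}_H\big(Du_{\kappa_n}(t,\psi),\mathcal C\big)^2\le\delta .
\]
\end{lemma}

\begin{proof}
We take $n$ large and drop it from the notation. All functions in this proof
vanish for $r>t$ and are bounded by $\|\psi\|_\infty$. So it suffices to
estimate distances in $L^1$. By Lemma \ref{forward}(ii) and \eqref{u1},
\[
\E\big\|Du(t,\psi)-\rho*(1_{\mathcal B_R}q)\big\|_{L^1}\le C_{t,\psi}/R .
\]
Let $\tau=t/m$, with $m$ an integer. For $1\le j<m$ and
$r\in[(j-1)\tau,j\tau)$, put $r':=(j+1)\tau$ and
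$\tilde q(r):=P_{r'-r}\,q(r')$, where $q(t):=\psi$. On the last interval put
$\tilde q:=0$. For $r<t-\tau$ and $h>0$, the Markov property gives
\begin{align*}
|q(r,z)-\tilde q(r,z)|
&\le\bE\big|q(r',\hat X_{r'},\hat Y_{r'})-q(r',x,\hat Y_{r'})\big|\\
&\le\bE\int_{x-h}^{x+h}|\partial_xq(r',x',\hat Y_{r'})|\,\d x'
+2\|\psi\|_\infty\bP\big(|\hat X_{r'}-x|>h\big).
\end{align*}
We integrate, use Lemma \ref{forward}(iii) and \eqref{Fbound}, and take
$h=\tau^{1/4}$. This gives
$\E\|1_{\mathcal B_R}(q-\tilde q)\|_{L^1}\le C_{t,\psi,R}\,\tau^{1/4}$.

On each cylinder $((j-1)\tau,j\tau)\times\mathcal B_R$, the derivatives of
$\tilde q$ in $r$ and $y$ are bounded by $C_{\tau,\psi}$, since $r'-r\ge\tau$.
Its derivative in $x$ is bounded in $L^1$ by Lemma \ref{forward}(iii). These
bounds are deterministic. By Rellich's theorem, $1_{\mathcal B_R}\tilde q$ lies
in a compact set $\mathcal C\subset H$ that depends only on $t,\psi,R,\tau$.
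Convolution with $\rho_n$ tends to the identity uniformly on $\mathcal C$. It
remains to choose $R$ large and then $\tau$ small.
\end{proof}

\begin{definition}\rm
A {\em scaling limit} is a family $u=(u(t,\psi))_{t\ge0,\psi\in\mathcal D}$ such
that, along some vanishing sequence, $u_{\kappa_n}(t,\psi)\to u(t,\psi)$ in
$L^2(\Omega)$ for all $t$ and $\psi$. The set of scaling limits is denoted by
$\A$.
\end{definition}

\begin{theorem}\label{limit}
Every vanishing sequence of cutoffs has a subsequence along which
$u_{\kappa_n}$ converges to a scaling limit. Every $u\in\A$ is adapted to
$(\F_t)$, centered, homogeneous and linear in $\psi$, and it satisfies
\eqref{u3} and \eqref{u4}. Moreover the following statements hold.
\begin{enumerate}
\item[(i)] If $t>0$ and $\psi\neq0$, then $\|u(t,\psi)\|_2\ge c_{t,\psi}>0$.
\item[(ii)] $\big\|u(t,\psi)-\xi(1_{[0,t]}P_{t-\cdot}\psi)\big\|_2
\le Ct^{1/2+\alpha}\|\partial_x\psi\|$.
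\item[(iii)] The nonlinear term converges in $L^2(\Omega)$ along the sequence
defining $u$, and $u$ solves \eqref{formal} in the sense that
\[
u(t,\psi)=\int_0^tu(r,\Delta_y\psi)\,\d r
+\lim_{n\to\infty}\frac12\int_0^t\la u_{\kappa_n}^2(r),\partial_x\psi\ra\,\d r
+\xi(1_{[0,t]}\psi).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{u3}, \eqref{q1} and Lemmas \ref{compact} and \ref{criterion}, the
sequence $u_{\kappa_n}(t,\psi)$ is relatively compact in $L^2(\Omega)$. Choose
a subsequence that converges for all rational $t$ and all $\psi$ in a countable
set $\mathcal D_0\subset\mathcal D$ which is dense in $L^2(\R^d)$. By \eqref{u3}
and \eqref{u4}, it converges for all $\psi$, locally uniformly in $t$. The
properties in the second sentence of the theorem pass to the limit. In the weak
form of \eqref{eq} every term other than the nonlinear one converges, and this
proves (iii).

For $0<\tau\le t$ let $f_\t:=1_{[t-\tau,t]}P_{t-\cdot}\psi$. As $n\to\infty$,
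the functions $1_Q(\rho*f_\t^\per)$ tend to $f_\t$ in $H$. So
\eqref{u2} gives
\begin{equation}\label{Dlin}
\limsup_{n\to\infty}\E\big\|1_{[t-\tau,t]}Du_{\kappa_n}(t,\psi)-f_\t\big\|_H^2
\le C\tau^{1+2\alpha}\|\partial_x\psi\|^2 .
\end{equation}
Taking $\tau=t$ and applying \eqref{CO}, we obtain (ii). Next we use the
duality $\E[F\xi(f_\t)]=\E\la DF,f_\t\ra_H$. Together with
\eqref{Dlin} and the Cauchy--Schwarz inequality, it yields
\[
\|u(t,\psi)\|_2\ge\|f_\t\|_H-C\tau^{1/2+\alpha}\|\partial_x\psi\| .
\]
Since $\tau^{-1/2}\|f_\t\|_H\to\|\psi\|$ as $\tau\to0$, this proves (i).
\end{proof}

\begin{remark}\rm
No relation between the viscosity, the mollifier and the periods is required,
and no factor is placed in front of the nonlinearity. By \eqref{u3}, each
$u(t,\cdot)$ has a version that is a random distribution.
\end{remark}

\section{Non-Gaussianity of the limits}\label{sec5}

\subsection{The right tail of the gradient}

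\begin{theorem}\label{tail}
Let $u\in\A$ and $t>0$, and let $\phi\in\mathcal D$ be nonnegative with
$\int\phi=1$. Set $G:=u(t,-\partial_x\phi)$ and
$\Lambda:=2\|\partial_x^2\phi\|_\infty$. Then, for all $\theta,v\ge0$,
\begin{equation}\label{mgf}
\E\,{\rm e}^{\theta G}\le\exp\Big(\frac\pi4\sqrt\Lambda\;\theta^{3/2}\Big),
\qquad
\P(G\ge v)\le\exp\Big(-\frac{64\,v^3}{27\pi^2\Lambda}\Big).
\end{equation}
In particular, $G$ is not Gaussian.
\end{theorem}

\begin{proof}
First let $u=u_\kappa$, with $\phi$ supported in $Q$. Consider the continuous
martingale
\[
M_r:=\E[G|\F_r]=-\la U_{t,t-r},\partial_x\phi\ra,\qquad M_0=0,\quad M_t=G .
\]
Since $\phi\ge0$, Taylor's formula gives $(\partial_x\phi)^2\le\Lambda\phi$. By
Jensen's inequality and Lemma \ref{forward},
\[
\|D_rG\|^2\le\Lambda\int q^{t,\phi}(r)\,\d z
=\Lambda\big(1+\la b_{t,t-r},\partial_x\phi\ra\big).
\]
The Clark--Ocone formula and \eqref{ole} now bound the quadratic variation of
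$M$ in terms of $M$ itself:
\begin{equation}\label{QV}
\frac{\d[M]_r}{\d r}\le\E\big[\|D_rG\|^2\,\big|\,\F_r\big]
\le\Lambda\big(1-(t-r)M_r\big).
\end{equation}
Define
\[
p(s):=\frac{\theta}{1+\Lambda\theta s^2/4},\qquad
\omega(s):=\frac\Lambda2\int_0^sp(s')^2\,\d s' .
\]
Then $p'=-\frac12\Lambda sp^2$. By It\^o's formula and \eqref{QV}, the process
$\exp\big(p(t-r)M_r+\omega(t-r)\big)$ is a positive local supermartingale.
Therefore
\[
\log\E\,{\rm e}^{\theta G}\le\omega(t)\le\omega(\infty)
=\frac\pi4\sqrt\Lambda\;\theta^{3/2}.
\]
Fatou's lemma extends this bound to $u\in\A$. The second inequality in
\eqref{mgf} follows from Markov's inequality, after optimizing in $\theta$.

By Theorem \ref{limit}(i), $G$ has positive variance. If it were Gaussian,
$\log\E\,{\rm e}^{\theta G}$ would be a positive multiple of $\theta^2$,
contradicting \eqref{mgf}.
\end{proof}

\subsection{An identity for the third moments}

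Fix $\chi\in\mathcal D$ with $0\le\chi\le1$ and $\chi=1$ near the origin. Put
$\chi_R(x,y):=\chi(x/R^d,y/R)$.

\begin{theorem}\label{third}
Let $u\in\A$, $0<t_1\le t_2$ and $\psi_1,\psi_2\in\mathcal D$. Then
\begin{multline}\label{ward}
\lim_{R\to\infty}\E\big[u(t_1,\chi_R)\,u(t_1,\psi_1)\,u(t_2,\psi_2)\big]\\
=t_1(t_2-t_1)\,\E\big[u(t_1,\psi_1)\,u(t_2,\partial_x\psi_2)\big].
\end{multline}
The right side is positive if $\psi_1=\partial_x\psi_2\ne0$ and $t_2-t_1>0$ is
small.
\end{theorem}

\begin{proof}
Let $(\kappa_n)$ be a sequence defining $u$. For large $n$ write
$F_i:=u_{\kappa_n}(t_i,\psi_i)$ and $F:=F_1F_2$. Constants in this proof may
depend on $t_i$ and $\psi_i$.

Shifting $\xi$ by $a1_{[0,t_1]\times Q}$ adds the force $a1_{[0,t_1]}$. We apply
Lemma \ref{gal} with $t_0=0$, $\dot c(0)=0$ and $\ddot c=a1_{[0,t_1]}$, so that
$c(t_2)-c(t_1)=at_1(t_2-t_1)$. By homogeneity, the mean of $F$ after the shift is
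\[
a^2t_1^2\int\psi_1\int\psi_2
+\E\Big[F_1\,u_{\kappa_n}\big(t_2,\psi_2(\cdot+at_1(t_2-t_1),\cdot)\big)\Big].
\]
Differentiating at $a=0$, we get
\begin{equation}\label{ward0}
\E\int_0^{t_1}\!\int D_rF\,\d z\,\d r
=t_1(t_2-t_1)\,\E\big[F_1\,u_{\kappa_n}(t_2,\partial_x\psi_2)\big].
\end{equation}

Let $f_R:=1_{[0,t_1]}P_{t_1-\cdot}\chi_R$. Then $0\le f_R\le1$, and $f_R\to1$
locally uniformly on $[0,t_1]\times\R^d$. Put
\[
\Theta_i:=\int_0^{t_1}\!\int(1-f_R)\,|D_rF_i|\,\d z\,\d r .
\]
By \eqref{u1}, $\|\Theta_i\|_2\le C$ and
$\lim_{R}\limsup_n\|\Theta_i\|_1=0$. The left side of \eqref{ward0} differs from
$\E[\xi(f_R)F]=\E\la f_R,DF\ra_H$ by at most
\[
\|F_1\|_4\|\Theta_2\|_{4/3}+\|F_2\|_4\|\Theta_1\|_{4/3}
\le C\big(\|\Theta_1\|_1^{1/2}+\|\Theta_2\|_1^{1/2}\big).
\]
By \eqref{u3}, $F$ is bounded in $L^2$, and it converges in $L^1$. Letting
$n\to\infty$ and then $R\to\infty$, we obtain \eqref{ward} with $\xi(f_R)$ in
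place of $u(t_1,\chi_R)$. By Theorem \ref{limit}(ii), these two variables differ
in $L^2$ by at most $C\|\partial_x\chi_R\|\le CR^{-1/2}$. This proves
\eqref{ward}. The last assertion follows from Theorem \ref{limit}(i) and
\eqref{u4}.
\end{proof}

\section{The attractor of the scaling group}\label{sec6}

If a field $u$ is a function of $\xi$, then $u_\lambda$ in \eqref{scaling} is a
function of the white noise $\xi_\lambda$. Let $S_\lambda u$ be the same function
evaluated at $\xi$. It has the law of $u_\lambda$, and
$S_\lambda S_{\lambda'}=S_{\lambda\lambda'}$. A change of variables in \eqref{eq}
gives $S_\lambda u_\kappa=u_{\kappa'}$, where
\begin{equation}\label{kappal}
\kappa'=\big(\lambda^{1-2\alpha}\nu,\
\lambda^{\alpha+\gamma}\rho(\lambda^\alpha x,\lambda^{1/2}y),\
\lambda^{-\alpha}N_1,\ \lambda^{-1/2}N_2\big).
\end{equation}
Enumerate as $(t_j,\psi_j)$ the pairs with $t_j\ge0$ rational and
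$\psi_j\in\mathcal D_0$, and set
\[
{\rm dist}(u,v):=\sum_{j\ge1}2^{-j}\big(1\wedge\|u(t_j,\psi_j)-v(t_j,\psi_j)\|_2\big).
\]
Consider a sequence in $\A$, or a sequence of solutions with vanishing cutoffs.
By \eqref{u3} and \eqref{u4}, it converges to an element of $\A$ in this
distance if and only if it converges in $L^2(\Omega)$ for every $t$ and $\psi$.

\begin{theorem}\label{attractor}
For $d=2,3$ the following statements hold.
\begin{enumerate}
\item[(i)] The set $\A$ is nonempty and compact, and $S_\lambda\A=\A$ for all
$\lambda>0$.
\item[(ii)] $\lim_{|\kappa|\to0}{\rm dist}(u_\kappa,\A)=0$.
\item[(iii)] Some mixture of the laws of the elements of $\A$ is the law of a
homogeneous, non-Gaussian field $u^*$ such that $u^*_\lambda$ has the same law
as $u^*$ for every $\lambda>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem \ref{limit} shows that $\A$ is nonempty and gives (ii). Given
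$v_n\in\A$, choose cutoffs with $|\kappa_n|\le1/n$ and
${\rm dist}(u_{\kappa_n},v_n)\le1/n$. A subsequence of $u_{\kappa_n}$, and hence
of $v_n$, converges to an element of $\A$. So $\A$ is compact.

For fixed $\lambda$, the map $S_\lambda$ consists of a change of time and test
function, followed by a unitary operator on $L^2(\Omega)$. It therefore
preserves convergence. By \eqref{kappal} it also preserves vanishing sequences,
apart from finitely many terms. Hence it is a homeomorphism of $\A$, with
inverse $S_{1/\lambda}$. This proves (i).

The maps $S_\lambda$ commute. By the Markov--Kakutani fixed point theorem, they
have a common invariant Borel probability measure $\mu$ on $\A$. The
finite-dimensional distributions of $u$ depend continuously on $u\in\A$, so we
may define the law of $u^*$ as $\int_\A{\rm Law}(u)\,\mu(\d u)$. This law is
homogeneous and self-similar. The bounds in Theorem \ref{limit}(i) and in
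\eqref{mgf} are uniform over $\A$, so they hold for $u^*$. As in the proof of
Theorem \ref{tail}, $u^*$ is not Gaussian.
\end{proof}

\begin{remark}\rm
Universality suggests that $\A$ is a single point. In that case the whole family
$u_\kappa$ would converge, and its limit would be self-similar. This remains
open.
\end{remark}

\appendix
\section{}

\subsection{Proof of Proposition \ref{wp}}\label{appA}
\begin{proof}
The process $W$ is continuous with values in $C^k$ for every $k$. Since $\nu>0$,
the mild form of \eqref{eq} has a unique local solution in $C^k$, by the
contraction principle. The function $v:=u-W$ solves
\[
(\partial_t-L+u\,\partial_x)v=-v\,\partial_xW+LW-W\partial_xW .
\]
Let $S:=\sup_{t\le T}\|W(t)\|_{C^2}$. The maximum principle gives
$|u|\le C_T(1+S)^2{\rm e}^{TS}$ up to time $T$. This bound has all moments, by
Fernique's theorem. We have $\|u^2\|_{C^k}\le C_k\|u\|_\infty\|u\|_{C^k}$, and
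$\partial_x{\rm e}^{tL}$ has norm at most $C(\nu t)^{-1/2}$ on $C^k$. So the
singular Gronwall inequality bounds every $C^k$ norm, and the solution is global.

The implicit function theorem, applied to the mild equation, gives the $C^1$
dependence and \eqref{lin}. Adaptedness and homogeneity follow from uniqueness.
Finally $\int_Qu=\int_QW$, so $u$ is centered.
\end{proof}

\subsection{A compactness criterion}
\begin{lemma}\label{criterion}
Let $F_n$ be random variables with $\sup_n\E(F_n^2+\|DF_n\|_H^2)<\infty$.
Suppose that for every $\delta>0$ there is a compact set $\mathcal C\subset H$
with $\limsup_n\E\,{\rm dist}_H(DF_n,\mathcal C)^2\le\delta$. Then $(F_n)$ is
relatively compact in $L^2(\Omega)$.
\end{lemma}

\begin{proof}
Choose a finite-dimensional subspace $V\subset H$ whose
$\sqrt\delta$-neighborhood contains $\mathcal C$. Then
$\limsup_n\E\,{\rm dist}_H(DF_n,V)^2\le4\delta$. Let $\Pi$ be the orthogonal
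projection of $L^2(\Omega)$ onto the polynomials of degree at most $m$ in the
variables $\xi(f)$, $f\in V$. Expand $F_n$ in Hermite polynomials, using an
orthonormal basis of $H$ that extends one of $V$. This gives
\[
\|F_n-\Pi F_n\|_2^2\le\E\,{\rm dist}_H(DF_n,V)^2+m^{-1}\E\|DF_n\|_H^2 .
\]
Since $\Pi$ has finite rank, and $\delta$ and $m$ are arbitrary, the sequence is
totally bounded.
\end{proof}

\end{document}
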